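# Near-Optimal Metric Compression in Arbitrary Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many bits are needed to record, up to distortion $\alpha$, all distances among $n$ points of a $d$-dimensional normed space. Indyk and Wagner showed that in $\ell_p^d$, about $d$ bits per point suffice for $\alpha=1+\epsilon$. We determine the whole trade-off between size and distortion for arbitrary norms. For every integer $k\ge1$ and every $\alpha$ with $4k-3<\alpha<4k+1$, the answer is $d^{1/k}$ bits per point up to logarithmic factors, once $n$ is a large enough polynomial in $d$. The upper bound holds in every norm. The lower bound is unconditional for every $k$, whereas the analogous statement for general metrics depends on the Erdős girth conjecture.

We also show that the same trade-off governs subsets of an arbitrary metric space with $2^d$ points. In $\ell_\infty^d$ we prove that $\Omega(d)$ bits per point are needed for every distortion below $5$.

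## 1 Introduction

A metric sketch is a bit string from which every distance in a data set can be approximately recovered. For Euclidean data, the Johnson–Lindenstrauss theorem [JL84] makes the size of the sketch independent of the dimension. Indyk and Wagner [IW17, IW22] found the optimal size, which is $\Theta(\epsilon^{-2}\log n+\log\log\Phi)$ bits per point for distortion $1+\epsilon$ and distances in $[1,\Phi]$.

For a general norm no such dimension reduction is available, and two incomparable bounds are known. The first uses the geometry. It gives distortion $1+\epsilon$ in any $\ell_p^d$ with $O((d+\log n)\log(1/\epsilon)+\log\log\Phi)$ bits per point [IW17]. The second ignores the geometry. It gives distortion $2k-1$ in any metric with about $n^{1/k}$ bits per point [TZ05].

When $n$ is much larger than $d$, neither bound says whether a constant distortion lets us spend polynomially fewer than $d$ bits on each point. A natural guess is that it does, and that the second bound holds with $d$ in place of $n$.

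**Our results.** The guess has the right exponents but the wrong thresholds. The exponent drops at the distortions $5,9,13,\dots$, rather than at $3,5,7,\dots$. Up to logarithmic factors, the worst case over $d$-dimensional norms is as follows.

| Distortion | $(1,5)$ | $(5,9)$ | $(9,13)$ | $(4k-3,\,4k+1)$ |
|---|---|---|---|---|
| Bits per point | $d$ | $d^{1/2}$ | $d^{1/3}$ | $d^{1/k}$ |

We give a sketch with distortion $(1+\epsilon)(4k-3)$ and $O(kd^{1/k}\log(n/\epsilon)+\log\log\Phi)$ bits per point, in every norm. Our main result is the matching lower bound: there is a norm in which any distortion below $4k+1$ requires $\Omega((d/\log d)^{1/k})$ bits per point. This holds even when $n=\mathrm{poly}(d)$ and $\Phi$ is a constant, and it assumes no conjecture.

The upper bound also applies to any metric on $d$-bit objects, such as the edit distance on strings of length $d$. It is again tight in the worst case over such metrics.

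We leave some questions open. Our bounds are a polylogarithmic factor apart, and they do not cover the threshold distortions themselves. The norm in the main lower bound is constructed for the purpose. For $\ell_\infty^d$ we prove tightness when $k\in\{1,2,3,4,6\}$ and $n$ is slightly superpolynomial in $d$; the other values of $k$ need the girth conjecture.

**Related Work.** Sketches of general metrics are known as distance oracles. The trade-off of Thorup and Zwick [TZ05] is optimal if the girth conjecture of Erdős [Erd64] holds, and that conjecture is known only for $k\in\{1,2,3,5\}$. The lower bound counts the subgraphs of a graph of high girth, an argument used by Matoušek [Mat96]. Bodwin and Lopez [BL26] recently avoided the conjecture in a different setting, that of degree fault tolerant spanners.

If each point must be sketched without seeing the others, then $\ell_\infty^d$ needs $\Omega(d/\alpha^2)$ bits per point [BJKS04], so a constant distortion gives no polynomial saving. Bao et al. [BBM+24] sketch $\ell_\infty^d$ with about $d^{O(1/\alpha)}$ bits, but they preserve distances only on average. Our sketches see the whole data set and are correct for every pair.

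**Our techniques.** The upper bound is a short adaptation of [TZ05]. We stop their sampling hierarchy when $n/d^{1-1/k}$ points remain, and describe these points geometrically at about $d$ bits each. Truncated hierarchies appear in earlier oracles, e.g. [AGH12]. Recording only a sparse set of seeds precisely is also used in the counting argument of Altschuler and Tikhomirov [AT25].

For the lower bound we take a graph of degree $\Delta$ and embed it so that each edge is independently either short (length $1$) or long (length $4k+1$). We do this in three steps.

First, we draw the graph so that every edge points in one of many nearly orthogonal directions, as in the Ruzsa–Szemerédi graphs of [FLN+02, GKK12]. A linear functional in a given direction stretches the edges of that direction to length $2k+1$, and is almost constant on all other edges. This costs only $O(\log\Delta)$ dimensions.

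Second, we add a tent of height $k$ at each endpoint of an edge. Depending on their signs, the two tents change its length by $\pm2k$. The linear part thus supplies half of the gap at almost no cost, and this is what doubles the thresholds.

Third, each vertex lies under only $O(\Delta^k)$ tents, so a random projection stores them in $O(\Delta^k\log\Delta)$ dimensions. The number of vertices enters only through a logarithm. We can therefore use a graph much larger than the girth conjecture would require, and such graphs are easy to build.

## 2 Preliminaries and Formal Statements

We use the model of [IW17]. Let $X=\{1,\dots,n\}$, let $\Phi\ge4$, and let $Y$ be a metric space. We write $\mathcal D_Y(n,\Phi)$ for the family of metrics $D$ on $X$ that are induced by a map $f:X\to Y$ and satisfy $1\le D(x,y)\le\Phi$ for $x\ne y$.

A sketching scheme consists of two algorithms, both of which may depend on $Y$, $n$ and $\Phi$. The summary algorithm receives $f$ and outputs $b$ bits. The estimation algorithm is deterministic, and receives these bits and two labels $x,y\in X$. The scheme has *distortion* $\alpha$ if every estimate lies in $[D(x,y),\alpha D(x,y)]$. We let $b_\alpha(\mathcal D)$ be the least $b$ for which the family $\mathcal D$ has such a scheme. Our lower bounds also hold for a randomized summary algorithm that succeeds with any positive probability. Logarithms are to base $2$.

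**Theorem 2.1 (upper bound).** *Let $Y$ be a $d$-dimensional normed space, or a metric space with at most $2^d$ points. For every integer $k\ge1$ and every $0<\epsilon\le1$,*
$$b_{(1+\epsilon)(4k-3)}(\mathcal D_Y(n,\Phi))=O\big(k\,d^{1/k}\,n\log(n/\epsilon)+n\log\log\Phi\big).$$

In particular, every $d$-dimensional norm admits distortion $O(\log d)$ with $O(\log d\log n+\log\log\Phi)$ bits per point.

In the next two theorems, an integer $k\ge1$ and a real $1\le\alpha<4k+1$ are fixed. The constant $K$ and the implied constants depend only on $k$ and $\alpha$, and $d$ is sufficiently large.

**Theorem 2.2 (lower bound).** *There is a $d$-dimensional normed space $Y$ such that for all $d^K\le n\le2^{d/2}$,*
$$b_\alpha(\mathcal D_Y(n,4k+2))=\Omega\big(n\,(d/\log d)^{1/k}\big).$$
*There is also a metric space with at most $2^d$ points for which the same holds with $\log^2d$ in place of $\log d$.*

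**Theorem 2.3 ($\ell_\infty$ metrics).** *Let $H$ be a bipartite multigraph with $N$ vertices and $d'\le d/2$ edges, with no isolated vertex and no cycle of length less than $2k$. For all $d^{K\log\log d}\le n\le2^{d/2}$ and $\Phi\ge K\log d$,*
$$b_\alpha(\mathcal D_{\ell_\infty^d}(n,\Phi))\ge\frac{n\,d'}{16N}.$$

Theorem 2.3 gives $\Omega(nd^{1/k})$ in the following cases.

- For $k=1$, take two vertices joined by parallel edges.
- For $k=2$, take a balanced complete bipartite graph.
- For $k=3,4,6$, use that for every prime power $q$ there is a $(q+1)$-regular bipartite graph of girth $2k$ on $\Theta(q^{k-1})$ vertices. These are the incidence graphs of projective planes and the graphs of [Ben66].

The girth conjecture supplies such graphs, up to constant factors in their density, for every $k$. For $k=1$, the theorem shows that the $O(nd)$ term in the bound of [IW17] cannot be improved at any distortion below $5$.

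## 3 Summary Algorithm

This section and the next prove Theorem 2.1. Call a number an *overestimate* of $D(x,y)$ if it lies in $[D(x,y),(1+\epsilon)D(x,y)]$.

### 3.1 Spanning Trees

For $Q\subseteq X$, let $T_Q$ be a minimum spanning tree of $(Q,D)$. We use the standard fact that every edge on the path from $x$ to $y$ in $T_Q$ has length at most $D(x,y)$. For a tree edge $e$, put $\ell(e)=\lceil\log D(e)\rceil$. The tree $T_Q$ and its values $\ell(e)$ take $O(|Q|(\log n+\log\log\Phi))$ bits to store.

**Lemma 3.1.** *Once $T_X$ and its values $\ell(e)$ are stored, a pair $x\neq y$ and an overestimate of $D(x,y)$ can be stored with $O(\log(n/\epsilon))$ further bits.*

*Proof.* Let $\ell$ be the largest value $\ell(e)$ on the tree path from $x$ to $y$. Then $2^{\ell-1}<D(x,y)\le n2^{\ell}$. We store $x$, $y$, and the least $i$ such that $2^{\ell-1}(1+\epsilon)^i\ge D(x,y)$. This $i$ is $O(\epsilon^{-1}\log n)$. ∎

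**Lemma 3.2.** *For every $Q\subseteq X$, overestimates of all distances within $Q$ can be stored with $O(|Q|(d\log(n/\epsilon)+\log\log\Phi))$ bits.*

*Proof.* If $Y$ has at most $2^d$ points, we store $x$ and $f(x)$ for each $x\in Q$.

Otherwise, let $\delta=\epsilon/(6n)$. By the volume bound, the unit ball of $Y$ has a $\delta$-net of size at most $(3/\delta)^d$. We store $T_Q$ and its values $\ell(e)$. For each tree edge $e=xy$, we also store a net point within $\delta$ of $2^{-\ell(e)}(f(y)-f(x))$. This determines the displacement along $e$ up to an error of norm at most $2\delta D(e)$.

Adding displacements along the tree path between any $x,y\in Q$ gives $f(y)-f(x)$ up to an error of norm at most $2\delta nD(x,y)=\epsilon D(x,y)/3$. The norm of the sum, divided by $1-\epsilon/3$, is an overestimate. ∎

### 3.2 Pivots and Bunches

The following notions are from [TZ05]. Let $s=d^{1/k}$ and $A_0=X$. For $i=0,\dots,k-2$, form $A_{i+1}$ by keeping each point of $A_i$ independently with probability $1/s$. The distance to an empty set is $\infty$.

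If $A_i\ne\emptyset$, the *pivot* $p_i(x)$ is a point of $A_i$ closest to $x$. For $i\le k-2$, the *bunch* of $x$ at level $i$ is
$$B_i(x)=\{w\in A_i: D(x,w)<D(x,A_{i+1})\}.$$
Order $A_i$ by distance from $x$. All of $B_i(x)$ precedes the first point of $A_{i+1}$ in this order, so $\mathbb E|B_i(x)|\le s$. Also, $\mathbb E|A_{k-1}|=n/s^{k-1}=ns/d$.

### 3.3 The Sketch

The sketch consists of:

- the tree $T_X$ and its values $\ell(e)$;
- for every $x$ and every pivot or bunch member $w\neq x$ of $x$, the pair $(x,w)$ and an overestimate of its distance, stored by Lemma 3.1;
- overestimates of all distances within $A_{k-1}$, stored by Lemma 3.2.

The three parts have expected sizes $O(n\log n+n\log\log\Phi)$, $O(kns\log(n/\epsilon))$ and $O(ns\log(n/\epsilon)+n\log\log\Phi)$. Some outcome of the sampling therefore meets the size bound of Theorem 2.1, and we use that outcome.

## 4 Estimation Algorithm

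Form the graph on $X$ whose edges are the pairs with a stored overestimate, weighted by these overestimates. We report the shortest-path distance in this graph. By the triangle inequality, the reported value is never below the true distance.

Fix $x\ne y$ and let $r=D(x,y)$. It remains to find a path of stored pairs from $x$ to $y$ whose true length is at most $(4k-3)r$. Suppose that for some $i\le k-2$,
$$D(x,A_i)\le ir\quad\text{and}\quad D(y,A_i)\le ir.\tag{1}$$
This holds for $i=0$. By (1), $D(y,p_i(x))\le(i+1)r$.

If $p_i(x)\in B_i(y)$, the path $x,p_i(x),y$ has length at most $(2i+1)r$, and we are done. Otherwise $D(y,A_{i+1})\le D(y,p_i(x))\le(i+1)r$. The same argument applies with $x$ and $y$ exchanged. So either we find a suitable path, or (1) holds for $i+1$.

If we reach $i=k-1$, then $D(p_{k-1}(x),p_{k-1}(y))\le(2k-1)r$. The path $x,p_{k-1}(x),p_{k-1}(y),y$ then has length at most
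$$(k-1)r+(2k-1)r+(k-1)r=(4k-3)r.$$
This proves Theorem 2.1. ∎

## 5 Running Times

Suppose that we can evaluate the norm and that points are given in an Auerbach basis, so that $\|v\|_\infty\le\|v\|\le d\|v\|_\infty$. We may then use the grid of side $\delta/d$ as the net in Lemma 3.2. This replaces $\log(n/\epsilon)$ by $\log(dn/\epsilon)$ in the size bound.

The summary algorithm repeats the sampling until the size is at most twice its expectation, which takes at most two attempts on average. Both algorithms then use polynomially many arithmetic operations and norm evaluations.

## 6 Lower Bounds

Fix $k\ge1$ and $\alpha<4k+1$. Choose a constant $0<\eta\le1/(4k)$ such that
$$\alpha\,(1+(2k+3)\eta)<4k+1-2\eta.\tag{2}$$

### 6.1 Frames

**Definition 6.1.** A *frame* consists of a finite simple graph $G=(V,E)$ whose edges are oriented from *tail* to *head*, a coloring $\chi:E\to C$, a map $z:V\to\mathbb R^m$, and linear functionals $(\lambda_c)_{c\in C}$ on $\mathbb R^m$. Let $G_c$ be $G$ without the edges of color $c$, and let $P_c$ be the set of endpoints of the edges of color $c$. We require:

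- **(F1)** If $e$ has tail $u$ and head $v$, then $\lambda_{\chi(e)}(z(v)-z(u))=1$, and $|\lambda_c(z(v)-z(u))|\le\eta$ for all $c\ne\chi(e)$.
- **(F2)** Each color class is a matching, and any two distinct vertices of $P_c$ are at distance at least $2k$ in $G_c$.

Graph distances ignore the orientation.

Let $\sigma\in\{\pm1\}^E$. A vertex $p\in P_c$ lies on a unique edge $e$ of color $c$. Put $\sigma_c(p)=\sigma(e)$ if $p$ is the head of $e$, and $\sigma_c(p)=-\sigma(e)$ if $p$ is its tail. Define
$$y^\sigma_c(u)=\sum_{p\in P_c}\sigma_c(p)\,\max\{0,\;k-\mathrm{dist}_{G_c}(u,p)\},\qquad F^\sigma_c(u)=(2k+1)\,\lambda_c(z(u))+y^\sigma_c(u).$$
We call the summands of $y^\sigma_c$ *tents*, and view $y^\sigma(u)$ and $F^\sigma(u)$ as vectors in $\mathbb R^C$.

**Lemma 6.2.** *For every frame and every $\sigma$:*

1. *The entries of $y^\sigma(u)$ are integers of absolute value at most $k$.*
2. *If $G$ has maximum degree at most $\Delta$, where $\Delta\ge2$, then $y^\sigma(u)$ has at most $2\Delta^k$ nonzero entries.*
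3. *For an edge $e=uv$, the quantity $\|F^\sigma(u)-F^\sigma(v)\|_\infty$ is at most $1+(2k+1)\eta$ if $\sigma(e)=-1$, and at least $4k+1$ if $\sigma(e)=+1$.*

*Proof.* The tent of $p$ is supported within distance $k-1$ of $p$ in $G_c$. If two tents of color $c$ had supports that intersect or are adjacent in $G_c$, their centers would be at distance at most $2k-1$. This contradicts (F2). So at most one tent of color $c$ is nonzero at any vertex, which gives part 1. Likewise, at most one is nonzero on the endpoints of any edge of $G_c$. Hence $y^\sigma_c$ changes by at most $1$ along every edge of $G_c$.

If $y^\sigma_c(u)\ne0$, some edge of color $c$ has an endpoint within distance $k-1$ of $u$. There are at most $2\Delta^{k-1}$ vertices within that distance, each meeting at most $\Delta$ edges. This gives part 2.

For part 3, let $e$ have tail $u$ and head $v$. If $c\ne\chi(e)$, then $e$ is an edge of $G_c$, so (F1) gives $|F^\sigma_c(v)-F^\sigma_c(u)|\le(2k+1)\eta+1$. If $c=\chi(e)$, then $y^\sigma_c(v)=k\sigma(e)$ and $y^\sigma_c(u)=-k\sigma(e)$. Therefore
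$$F^\sigma_c(v)-F^\sigma_c(u)=2k+1+2k\sigma(e),$$
which equals $1$ when $\sigma(e)=-1$ and $4k+1$ when $\sigma(e)=+1$. ∎

The next lemma turns such configurations into a bound on the sketch size. We write $\oplus_\infty$ for the direct sum with the maximum norm.

**Lemma 6.3.** *Let $Z$ be a normed space of dimension $d_0\le d/2$, and let $\Sigma\subseteq\{\pm1\}^E$ be nonempty. Suppose that maps $g^\sigma:V\to Z$, for $\sigma\in\Sigma$, take values in a common set of diameter at most $\Phi$. Suppose also that for every edge $e=uv$,*
$$\|g^\sigma(u)-g^\sigma(v)\|\ \begin{cases}\le1+(2k+3)\eta&\text{if }\sigma(e)=-1,\\ \ge4k+1-2\eta&\text{if }\sigma(e)=+1.\end{cases}\tag{3}$$
*Let $Y=Z\oplus_\infty\ell_\infty^{d-d_0}$. Then for $|V|\le n\le2^{d/2}$,*
$$b_\alpha(\mathcal D_Y(n,\Phi))\ge\frac{n}{2|V|}\log|\Sigma|.$$

*Proof.* Split $X$ into $t=\lfloor n/|V|\rfloor$ copies of $V$ and a remainder. Given $\sigma_1,\dots,\sigma_t\in\Sigma$, map the $j$-th copy into $Z$ by $g^{\sigma_j}$. Map the remainder to any one of the image points. In the second summand of $Y$, assign to the $n$ labels fixed distinct binary strings supported on the first $\lceil d/2\rceil$ coordinates.

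The second summand replaces each distance between distinct labels by its maximum with $1$. So the resulting metric belongs to $\mathcal D_Y(n,\Phi)$, and (3) still holds within each copy.

By (2), an estimate with distortion $\alpha$ distinguishes the two cases of (3). The sketch therefore determines $\sigma_1,\dots,\sigma_t$, and must have at least $t\log|\Sigma|$ bits. Finally, $t\ge n/(2|V|)$. ∎

### 6.2 Building a Frame

**Lemma 6.4.** *For every sufficiently large integer $\Delta$ there is a frame with maximum degree at most $\Delta$ and $|E|\ge\Delta|V|/64$, in which $m=O(\log\Delta)$ and $|V|,|C|\le\Delta^{O(1)}$. Moreover, $z(u)\in\{0,1\}^m$ and $\lambda_c(z(u))\in[0,1]$ for all $u$ and $c$.*

*Proof.* We first build a dense graph that satisfies (F1), and then sparsify it to obtain (F2).

*The dense graph.* Fix an odd integer $a$ with $a^\eta\ge2^{4k+7}$. Let
$$w=\lceil\log\Delta\rceil,\qquad m=aw,\qquad |C|=2^{(2k+2)w}.$$
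Let $L$ and $R$ be the families of subsets of $\{1,\dots,m\}$ of sizes $(m-w)/2$ and $(m+w)/2$, respectively. Then $|L|=|R|$. Put $V=L\cup R$, and let $z(u)$ be the indicator vector of $u$.

Choose independent uniformly random $w$-element sets $t_c\subseteq\{1,\dots,m\}$, for $c\in C$. Whenever $u\in L$ is disjoint from $t_c$, add an edge of color $c$ with tail $u$ and head $u\cup t_c$. Call this graph $G_0$, and put
$$\lambda_c(x)=\frac1w\sum_{i\in t_c}x_i.$$

For $c\ne c'$, take a union bound over the subsets of $t_c$ of size $\lceil\eta w\rceil$. It gives
$$\Pr\big[\,|t_c\cap t_{c'}|\ge\eta w\,\big]\le2^wa^{-\eta w}.$$
Since $|C|^22^wa^{-\eta w}\le2^{-2w}\le1/4$, with probability at least $3/4$ all these intersections have size less than $\eta w$. In that case $G_0$ is simple and satisfies (F1). Each color class is a matching.

A fixed vertex, on either side, meets an edge of a given color with probability
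$$\pi=\prod_{i=0}^{w-1}\frac{(m+w)/2-i}{m-i}\ge2^{-w}.$$
Its degree is thus binomial with mean $\mu=\pi|C|\ge\Delta^{2k+1}$. By the Chernoff bound, some degree exceeds $2\mu$ with probability at most $2^me^{-\mu/3}$, which is at most $1/4$ for large $\Delta$.

Fix sets $t_c$ for which $G_0$ is simple, satisfies (F1), and has maximum degree at most $2\mu$. By symmetry each color has exactly $\pi|L|$ edges, so $G_0$ has $\mu|L|$ edges.

*Sparsification.* Keep each edge of $G_0$ independently with probability $q=\Delta/(16\mu)$. Call a kept edge $e$ of color $c$ *bad* if one of the following holds:

- (i) An endpoint of $e$ meets at least $\Delta$ other kept edges.
- (ii) Some path of between $1$ and $2k-1$ kept edges, none of color $c$, joins an endpoint of $e$ to a different vertex that lies on a kept edge of color $c$.

Condition on $e$ being kept. Each endpoint meets at most $2\mu q=\Delta/8$ other kept edges in expectation. By Markov's inequality, (i) has probability at most $1/4$.

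For (ii), fix the path length $j\le2k-1$. At most $2(2\mu)^j$ paths of this length start at an endpoint of $e$. If such a path ends on an edge $e'\ne e$ of color $c$, then $e'$ is determined by the path. The path and $e'$ are all kept with probability $q^{j+1}$. Also, at most $(2\mu)^{j-1}$ paths of length $j$ join the two endpoints of $e$, and each is kept with probability $q^j$. Hence
$$\Pr[\text{(ii)}]\le\sum_{j=1}^{2k-1}\Big(2q(\Delta/8)^j+q(\Delta/8)^{j-1}\Big)\le6kq\Delta^{2k-1}\le\frac k\Delta\le\frac14.$$

Let $G$ consist of the kept edges that are not bad. Excluding (i) bounds the degrees of $G$ by $\Delta$, and excluding (ii) gives (F2). Each edge of $G_0$ belongs to $G$ with probability at least $q/2$. So for some outcome, $|E|\ge q\mu|L|/2=\Delta|V|/64$. Finally, $|V|\le2^m\le(2\Delta)^a$. ∎

### 6.3 Reducing the Dimension

We now prove Theorem 2.2. Take the frame of Lemma 6.4. The vectors $F^\sigma(u)$ have $|C|$ coordinates, which is far too many. However, their linear part is determined by $z(u)\in\mathbb R^m$, and their other part is sparse. We compress the sparse part with a random sign matrix, as in [Ach03].

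Let
$$r=\big\lceil4k^2\eta^{-2}\Delta^k\ln(4|V||C|)\big\rceil=O(\Delta^k\log\Delta).$$
Choose independent uniform vectors $a_c\in\{\pm1/\sqrt r\}^r$ for $c\in C$, and put
$$\hat y^\sigma(u)=\sum_{c\in C}y^\sigma_c(u)\,a_c\in\mathbb R^r.$$
Say that $\sigma$ is *preserved* if $|\langle a_c,\hat y^\sigma(u)\rangle-y^\sigma_c(u)|\le\eta$ for all $u\in V$ and $c\in C$.

**Lemma 6.5.** *For some choice of the vectors $a_c$, at least half of all $\sigma\in\{\pm1\}^E$ are preserved.*

*Proof.* Fix $\sigma$, $u$ and $c$, and condition on $a_c$. Since $\langle a_c,a_c\rangle=1$, the error equals
$$\sum_{c'\ne c}y^\sigma_{c'}(u)\langle a_c,a_{c'}\rangle.$$
This is a linear combination of independent random signs. By Lemma 6.2, the squares of its coefficients sum to at most $\|y^\sigma(u)\|_2^2/r\le2k^2\Delta^k/r$. By Hoeffding's inequality, its absolute value exceeds $\eta$ with probability at most
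$$2\exp\Big(-\frac{\eta^2r}{4k^2\Delta^k}\Big)\le\frac1{2|V||C|}.$$
By a union bound, each $\sigma$ is preserved with probability at least $1/2$. Averaging over $\sigma$ proves the lemma. ∎

*Proof of Theorem 2.2.* Fix vectors $a_c$ as in Lemma 6.5, and let $\Sigma$ be the set of preserved sign vectors. On $\mathbb R^m\times\mathbb R^r$, define the seminorm
$$\|(x,y)\|=\max_{c\in C}\big|(2k+1)\lambda_c(x)+\langle a_c,y\rangle\big|,$$
and let $Z$ be the quotient by its kernel. Note that $Z$ does not depend on $\sigma$.

For $\sigma\in\Sigma$, let $g^\sigma(u)$ be the class of $(z(u),\hat y^\sigma(u))$. The $c$-th functional in the seminorm takes on $g^\sigma(u)$ a value within $\eta$ of $F^\sigma_c(u)$. Part 3 of Lemma 6.2 therefore gives (3). Moreover, $F^\sigma_c(u)\in[-k,3k+1]$ always. So all the points $g^\sigma(u)$ lie in a set of diameter at most $4k+1+2\eta\le4k+2$.

The dimension of $Z$ is at most $m+r=O(\Delta^k\log\Delta)$. We can thus choose $\Delta=\Theta((d/\log d)^{1/k})$ so that this dimension is at most $d/2$. Then $|V|\le d^K$ for a constant $K$. Since $\log|\Sigma|\ge|E|-1\ge\Delta|V|/128$, Lemma 6.3 gives
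$$b_\alpha(\mathcal D_Y(n,4k+2))\ge n\Delta/256$$
for all $d^K\le n\le2^{d/2}$. This proves the first statement.

For the second statement, observe that $\sqrt r\,\hat y^\sigma(u)$ is an integer vector with entries at most $2k\Delta^k$ in absolute value. Hence all the points of $Y$ used in the proof of Lemma 6.3 lie in one fixed set of size at most
$$2^m\,(4k\Delta^k+1)^r\,2^{\lceil d/2\rceil}=2^{\lceil d/2\rceil+O(\Delta^k\log^2\Delta)}.$$
For a suitable $\Delta=\Theta((d/\log^2d)^{1/k})$, this is at most $2^d$. We take this set as the ambient metric space. ∎

### 6.4 $\ell_\infty$ Metrics

In $\ell_\infty^d$ we cannot use the projection, so each color needs its own coordinate. We obtain a frame with few colors by lifting $H$.

*Proof of Theorem 2.3.* Orient the edges of $H$ from one side to the other, and let $C=E(H)$. Let $m=\lceil4\eta^{-2}\ln d\rceil$. By Hoeffding's inequality and a union bound, there are vectors $t_c\in\{\pm1\}^m$ with $|\langle t_c,t_{c'}\rangle|\le\eta m$ for all $c\ne c'$.

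Put
$$V=V(H)\times\{1,\dots,2m\}^m,\qquad z(h,x)=x,\qquad\lambda_c(x)=\langle t_c,x\rangle/m.$$
For each edge $c$ of $H$, from $h$ to $h'$, add an edge of color $c$ from $(h,x)$ to $(h',x+t_c)$ whenever both are vertices. This graph is simple and satisfies (F1). Each color class is a matching with $(2m-1)^m\ge(2m)^m/2$ edges.

Next we thin out each color $c$. Partition $\mathbb R/2\mathbb Z$ into four half-open arcs of length $1/2$. Keep only the edges of color $c$ whose tail has its $\lambda_c$-value in the most popular arc. The remaining graph $G$ has $|E|\ge d'|V|/(8N)$.

We verify (F2), considering the two kinds of pairs in $P_c$.

- *Two tails, or two heads.* They lie over the same vertex of $H$. A path between them projects to a closed walk in $H$ in which consecutive edges are distinct. Such a walk contains a cycle, so its length is at least $2k$.
- *A tail and a head.* Their $\lambda_c$-values differ by more than $1/2$, because of the thinning. A path of at most $2k-1$ edges in $G_c$ changes $\lambda_c$ by at most $(2k-1)\eta<1/2$, so no such path joins them.

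Now apply Lemma 6.3 with $Z=\ell_\infty^{d'}$, $\Sigma=\{\pm1\}^E$ and $g^\sigma=F^\sigma$. Condition (3) holds by Lemma 6.2. All coordinates are at most $2m(2k+1)+k=O(\log d)$ in absolute value, and $|V|\le d(2m)^m=d^{O(\log\log d)}$. The space $Y$ is $\ell_\infty^d$, and the sketch needs at least
$$\frac{n}{2|V|}\,|E|\ge\frac{nd'}{16N}$$
bits. ∎

## References

[Ach03] D. Achlioptas. Database-friendly random projections: Johnson–Lindenstrauss with binary coins. *J. Comput. Syst. Sci.* 66 (2003).

[AGH12] R. Agarwal, P. B. Godfrey, S. Har-Peled. Faster approximate distance queries and compact routing in sparse graphs. arXiv:1201.2703.

[AT25] D. J. Altschuler, K. Tikhomirov. Metric dimension reduction modulus for superlogarithmic distortion. arXiv:2507.02785.

[BBM+24] Y. Bao, A. Baweja, N. Menand, E. Waingarten, N. White, T. Zhang. Average-distortion sketching. arXiv:2411.05156.

[Ben66] C. T. Benson. Minimal regular graphs of girths eight and twelve. *Canad. J. Math.* 18 (1966).

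[BJKS04] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. *J. Comput. Syst. Sci.* 68 (2004).

[BL26] G. Bodwin, A. Lopez. Unconditional lower bounds for degree fault tolerant spanners. arXiv:2607.07576.

[Erd64] P. Erdős. Extremal problems in graph theory. In *Theory of Graphs and its Applications*, 1964.

[FLN+02] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.

[GKK12] A. Goel, M. Kapralov, S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.

[IW17] P. Indyk, T. Wagner. Near-optimal (Euclidean) metric compression. SODA 2017. arXiv:1609.06295.

[IW22] P. Indyk, T. Wagner. Optimal (Euclidean) metric compression. *SIAM J. Comput.* 51 (2022). arXiv:2110.03152.

[JL84] W. B. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26 (1984).

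[Mat96] J. Matoušek. On the distortion required for embedding finite metric spaces into normed spaces. *Israel J. Math.* 93 (1996).

[TZ05] M. Thorup, U. Zwick. Approximate distance oracles. *J. ACM* 52 (2005).
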